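\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{notations}[thm]{Notations}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\eps}{\varepsilon}
\begin{document}
\title[Free summands of higher Chow groups]
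{Free summands of the higher Chow groups of smooth projective complex varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $X$ be a smooth projective variety of dimension $n$ over $\C$, and let
$CH^p(X,q)=H^{2p-q}(X,\Z(p))$ be Bloch's higher Chow groups \cite{B1}. For
$q=0$ the degree of a cycle is a non-trivial homomorphism to $\Z$. For
$q\geq 1$ no such invariant comes from cohomology, since the image of
$CH^p(X,q)$ in $H^{2p-q}(X(\C),\Z)$ is torsion. One is led to ask whether
$CH^p(X,q)$ and $K_q(X)$ are always divisible modulo torsion, that is, whether
\begin{equation*}
CH^p(X,q)\otimes\Q/\Z=0 \mbox{ \ \ \ and \ \ \ } K_q(X)\otimes\Q/\Z=0
\mbox{ \ \ \ for \ } q\geq 1. \tag{$*$}
\end{equation*}

A good deal is known in this direction. For a point, $(*)$ follows from Suslin's
computation of the $K$-theory of algebraically closed fields \cite{Su1}.
Colliot-Th\'el\`ene and Raskind \cite{CR} proved that $H^0(X,\sK_2)$ and
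$H^1(X,\sK_2)=CH^2(X,1)$ are sums of a finite group and a divisible one, and
Pedrini and Weibel \cite{PW} determined the structure of the higher $K$-groups
of surfaces. The analogue of $(*)$ for \'etale motivic cohomology holds in all
bidegrees (see \cite{Ka}, \cite{RS}). By the comparison theorems of Suslin
\cite{Su2} and Voevodsky \cite{Vo}, the first equality in $(*)$ holds for
$p\geq n$ and for $p\leq q+1$. In the remaining range, Colliot-Th\'el\`ene and
Schreieder \cite{CS} recently showed that all steps of the Bloch--Ogus
filtration on motivic cohomology, except the last one, are divisible up to
torsion.

Results in the opposite direction began with Bloch and Esnault \cite{BE}, who
found homologically trivial cycles in $CH^2(X)$ which are not divisible. Their
method, based on $p$-adic Hodge theory, was extended by Schoen \cite{Sc} and
Totaro \cite{To}. For $q\geq 1$, Alexandrou and Zhou \cite{AZ} constructed
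varieties with $CH^p(X,q)/m$ infinite. Their classes are torsion, and so vanish
in $CH^p(X,q)\otimes\Q/\Z$. To our knowledge no counterexample to $(*)$ was
known.

In this article we show that $(*)$ fails in every case which is not covered by
the comparison theorems. It fails for all primes at once, because there are
non-trivial homomorphisms to $\Z$.

\begin{thm1}
Let $p$, $q$ and $n$ be integers, with $q\geq 1$.
\begin{enumerate}
\item If $q+2\leq p\leq n-1$, then for every $r\geq 1$ there exists a smooth
connected projective complex variety $X$ of dimension $n$ such that $\Z^r$ is a
direct summand of $CH^p(X,q)$. In particular
$CH^p(X,q)\otimes\Q_\ell/\Z_\ell\neq 0$ for every prime $\ell$.
\item In all other cases $CH^p(X,q)\otimes\Q/\Z=0$ for every smooth projective
complex variety $X$ of dimension $n$.
\end{enumerate}
\end{thm1}

Part (ii) is the known consequence of \cite{Su2} and \cite{Vo} mentioned above.
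It is included to show that the range in (i) is the exact one. The first case of
(i) is $CH^3(X,1)$ for a fourfold $X$.

\begin{thm2}
For $q\geq 1$, $n\geq q+3$ and $r\geq 1$ there exists a smooth connected
projective complex variety $X$ of dimension $n$ such that $\Z^r$ is a direct
summand of $K_q(X)$.
\end{thm2}

The homomorphisms to $\Z$ are linking numbers. For $p\geq q+2$, both the cycles
defining $CH^p(X,q)$ and the relations between them are supported on divisors.
If $2p-q=n+1$, a higher Chow cycle therefore has a well-defined linking number
with any topological $n$-cycle which bounds in $X$ and which can be pushed off
all divisors in a coherent way. The vanishing torus of a sufficiently deep
degeneration can be pushed off all divisors, and so can its translates under
monodromy. A linear relation among these translates gives the required
$n$-cycle. To see that the linking number is not identically zero, we need higher
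Chow cycles which move with $X$ and have a non-trivial class on the total space
of the family. They are obtained from the two rulings of a four dimensional
quadric, which come together when the quadric degenerates to a cone.

Several ingredients have antecedents. The difference of the two rulings is the
cycle used by Griffiths \cite{Gr} to separate homological from algebraic
equivalence, and the passage to the total space of the family goes back to
\cite{Gr} and to Nori \cite{No}. Cycle classes with supports in a divisor are
those of Bloch--Ogus theory \cite{BO}, and the link between coniveau and
non-divisibility is due to \cite{BE}. Integration over a vanishing torus is a
topological form of the iterated residues in Gabber's appendix to \cite{CG}.
Proposition \ref{tubes} is a variant, for an open variety and the orbit of a
single class, of Schnell's theorem on the tube mapping \cite{Sn}.

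After recalling in section 1 what we need about higher Chow groups, we define the
linking numbers in section 2. The higher Chow cycles are constructed in
section 3, on an open variety of dimension $n+1$. In section 4 we study the
monodromy of a system of projective hypersurfaces in this variety. The two
theorems are proved in section 5.

\section{Higher Chow groups and cycle classes}

Homology and cohomology of complex varieties refer to the classical topology.
The coefficients are $\Z$ unless stated otherwise, and Tate twists are omitted.

\begin{notations}\label{notations}
We use the cubical description of higher Chow groups (see \cite{Le}). Let
$\square^q=\A^q$, with coordinates $a_1,\ldots,a_q$ and with facets $a_j=0$ and
$a_j=1$. For a smooth quasi-projective variety $M$, a cycle of codimension $p$ on
$M\times\square^q$ which meets all faces properly and restricts to zero on each
facet defines a class in $CH^p(M,q)$. The graph of a morphism
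$(a_1,\ldots,a_q):M\to(\A^1-\{0,1\})^q$ represents, up to sign, the product of the
$q$ units $a_j/(a_j-1)\in CH^1(M,1)$.

For $D\subset M$ closed, $CH^p_D(M,q)$ denotes the group with supports in $D$.
These groups are contravariant in the pair $(M,M-D)$. They commute with passage
to the generic point and to algebraic extensions of the ground field. By
\cite{B3} one has exact sequences
\begin{equation}\label{loc}
CH^p(M-D,q+1)\to CH^p_D(M,q)\to CH^p(M,q)\to CH^p(M-D,q).
\end{equation}
Over $\C$ there are cycle class maps (see \cite{B2})
$$
\cl: CH^p_D(M,q)\longrightarrow H^{2p-q}(M,M-D),
$$
compatible with pull-backs, products and change of supports. The class of a unit
$u$ is $\frac{1}{2\pi i}\,d\log u$. For $D=M$ the image of $\cl$ in complex
cohomology lies in the step $F^p$ of the Hodge filtration.
\end{notations}

\begin{lemma}\label{support}
Let $M$ be a smooth irreducible quasi-projective variety over a field.
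\begin{enumerate}
\item If $p\geq q+2$, then $\varinjlim_D CH^p_D(M,q)\to CH^p(M,q)$ is an
isomorphism, where $D$ runs through the closed subsets $D\neq M$.
\item If $M$ is projective over $\C$ and $q\geq 1$, then the image of
$CH^p(M,q)$ in $H^{2p-q}(M)$ is torsion.
\end{enumerate}
\end{lemma}
\begin{proof}
For a field $L$ and $j<p$ there are no cycles of codimension $p$ on
$\square^j_L$. Hence the outer terms of (\ref{loc}) vanish in the limit, which
gives (i). In (ii), the image in $H^{2p-q}(M,\C)$ lies in
$F^p\cap\overline{F^p}$, and this is zero since $2p>2p-q$.
\end{proof}

\begin{proof}[Proof of theorem 1, \textup{(ii)}]
The group $CH^p(X,q)\otimes\Q/\Z$ embeds in the higher Chow group with
coefficients $CH^p(X,q;\Q/\Z)$. The cycle class map
$$
CH^p(X,q;\Q/\Z)\longrightarrow H^{2p-q}(X,\Q/\Z)
$$
is injective for $2p-q\leq p+1$ by the Beilinson--Lichtenbaum conjecture, proved
in \cite{Vo}, and it is bijective for $p\geq n$ by \cite{Su2}. On
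$CH^p(X,q)\otimes\Q/\Z$ it is zero, by \ref{support} (ii).
\end{proof}

\section{Vanishing tori and linking numbers}

\begin{notations}\label{trace}
Let $\sX\to S$ be a smooth projective morphism of complex manifolds, and let $X$
be the fibre over a base point. Transporting a class $x\in H_n(X)$ along a loop
$\gamma$ sweeps out a class
$$
\tr(\gamma,x)\in H_{n+1}(\sX,X),
$$
the {\it trace} of $x$. It depends only on the homotopy class of $\gamma$.
Writing $\mu\gamma$ for $\gamma$ followed by $\mu$, one has
\begin{equation}\label{cocycle}
\partial\,\tr(\gamma,x)=\gamma x-x \mbox{ \ \ and \ \ }
\tr(\mu\gamma,x)=\tr(\mu,\gamma x)+\tr(\gamma,x).
\end{equation}
\end{notations}

In the rest of this section, $\sY$ is an integral complex variety of dimension
$n+1$, and $\phi:\sY\to\A^1$ is a projective morphism. It is smooth, with
connected fibres $X_t$, over a dense open subset $T\subset\A^1-\{0\}$. We write
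$\sY_T=\phi^{-1}(T)$.

\begin{ass}\label{toric}
There is a non-singular point $P\in\sY$, with holomorphic coordinates
$z_0,\ldots,z_n$ centered at $P$, such that
$$
\phi=z_0z_1\cdots z_n+(\mbox{terms of order}\geq n+2).
$$
\end{ass}

The letter $\sD$ will denote a Zariski closed subset $\sD\neq\sY$. Outside of a
finite subset $\Sigma_\sD\subset\C$, the pair $(\sY,\sD)$ is a topological fibre
bundle over $\C$ (\cite{Ve}, 5.1). We use a small real number $\eps>0$ as base
point, where the meaning of ``small'' depends on $\sD$. Transport along the real
axis identifies the homology groups of $X_\eps$, of $X_\eps-\sD$ and of the pair
$(X_\eps,X_\eps-\sD)$ for all small $\eps$. With this understood, we write $X$
instead of $X_\eps$.

\begin{lemma}\label{torus}
There are classes $c_\sD\in H_n(X-\sD)$ such that $c_{\sD'}$ maps to $c_\sD$ for
$\sD\subset\sD'$. The class $c=c_\emptyset\in H_n(X)$ has the following
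properties.
\begin{enumerate}
\item The image of $c$ in $H_n(\sY)$ is zero.
\item Let $v$ be a holomorphic function near $P$, with $v(P)\neq0$. Assume that
for all small $\eps$ there is a holomorphic $n$-form $\omega_\eps$ on $X_\eps$
which is given, in a fixed neighbourhood of $P$, by
$$
\omega_\eps=v\cdot\frac{dz_1\wedge\cdots\wedge dz_n}{\partial\phi/\partial z_0}.
$$
Then $c$ is not torsion.
\end{enumerate}
\end{lemma}
\begin{proof}
Substitute $z_j=\tau w_j$. The equation $\phi=\tau^{n+1}$ becomes
$$
w_0w_1\cdots w_n+\tau\psi_1(w_0,\ldots,w_n)+\tau^2\psi_2(w_0,\ldots,w_n)+\cdots=1,
$$
where the $\psi_k$ are polynomials. Let $w=(w_1,\ldots,w_n)$. By the implicit
function theorem there is a solution
$$
w_0=(w_1\cdots w_n)^{-1}+\tau e_1(w)+\tau^2e_2(w)+\cdots,
$$
holomorphic in a connected neighbourhood of $(\C^*)^n\times\{0\}$ in
$(\C^*)^n\times\C$. Solving recursively, one sees that the $e_k$ are Laurent
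polynomials. We obtain a holomorphic map
$\Phi(w,\tau)=\tau\cdot(w_0,w_1,\ldots,w_n)$ to $\sY$, with
$\phi\circ\Phi=\tau^{n+1}$. Its composite with $(z_1,\ldots,z_n,\phi)$ is
$(\tau w,\tau^{n+1})$, so $\Phi$ is a local isomorphism for $\tau\neq0$.

Fix real numbers $\alpha_1,\ldots,\alpha_n$, linearly independent over $\Q$. For
$R\geq1$ consider the oriented torus
$$
\T_R=\{w;\ |w_j|=R^{\alpha_j}\mbox{ for }j=1,\ldots,n\}.
$$
Given $\sD$, choose a holomorphic function $h\neq0$ near $P$ which vanishes on
$\sD$. Then $h\circ\Phi$ is not identically zero, and the coefficients of its
expansion in $\tau$ are Laurent polynomials in $w$. Hence
$$
h\circ\Phi=\tau^k(h^*(w)+O(\tau))
$$
for some $k$ and a Laurent polynomial $h^*\neq0$. Different monomials have
different orders of growth on $\T_R$. So for $R$ larger than some $R_0$ one
monomial of $h^*$ dominates the sum of the others, and $h^*$ has no zero on
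$\T_R$. For such $R$ and for small $\eps$, the torus
$\Phi(\T_R,\eps^{1/(n+1)})$ lies in $X_\eps-\sD$, and it varies continuously
with $\eps$. Let $c_\sD$ be its class.

For $R_0<R<R'$ the union of the tori $\T_{R''}$ with $R\leq R''\leq R'$ is
compact, so for small $\eps$ its image avoids $\sD$ as well. Hence $c_\sD$ is
independent of $R$, and thereby of $h$. Using the same $h$ for $\sD\subset\sD'$
one obtains the compatibility.

The class $c$ is represented in a coordinate ball around $P$, which gives (i).
Since $(\partial\phi/\partial z_0)\circ\Phi=\tau^n(w_1\cdots w_n+O(\tau))$, one has
$$
\lim_{\eps\to0}\int_c\omega_\eps
=v(P)\int_{\T_R}\frac{dw_1\wedge\cdots\wedge dw_n}{w_1\cdots w_n}
=(2\pi i)^nv(P)\neq0,
$$
and (ii) follows.
\end{proof}

Next we transport the whole system $\{c_\sD\}$ along a loop. No fixed loop avoids
all the sets $\Sigma_\sD$, so we let the loop move with the base point. Call
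$\gamma$ a {\it polygon} if it is a piecewise linear loop in $\C$, based at $0$,
without horizontal edges. Each horizontal line meets $\gamma$ in finitely many
points. Hence, given $\sD$, the translate $\gamma+\eps$ avoids $\Sigma_\sD$ for
all small $\eps>0$. Transport along $\gamma+\eps$ defines an automorphism of
$H_n(X-\sD)$, again denoted by $\gamma$. It is independent of $\eps$, and it
commutes with the maps induced by inclusions $\sD\subset\sD'$.

Every element of $\pi_1(T,\eps)$ is represented by $\gamma+\eps$ for some polygon
$\gamma$. Indeed, take $b$ on the positive imaginary axis, close to $0$. Go from
$0$ to $b$, follow a suitable piecewise linear loop in $T$ based at $b$, and
return to $0$.

Let $\bar K$ be the algebraic closure of $\C(t)$ in the field of convergent
Puiseux series in $t$. It is algebraically closed, and each of its elements has a
value at every small $\eps>0$. Let $\bar X$ be the geometric generic fibre of
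$\phi$ over $\bar K$. For $\xi\in CH^p(\sY_T,q)$ we denote its pull-back to
$\bar X$ by $\bar\xi$.

\begin{prop}\label{linking}
Assume that $q\geq1$, $p\geq q+2$ and $2p-q=n+1$. Let $\zeta\in H_{n+1}(\sY_T)$
be a class whose image in $H_{n+1}(\sY_T,X)$ is of the form
$$
\sum_i m_i\,\tr(\gamma_i,c),\mbox{ \ \ \ with \ }m_i\in\Z\mbox{ \ and \ }
\gamma_i\in\pi_1(T,\eps).
$$
Then there exists a homomorphism $\lambda:CH^p(\bar X,q)\to\Z$ with
$$
\lambda(\bar\xi)=\langle\cl(\xi),\zeta\rangle\mbox{ \ \ \ for all \ }
\xi\in CH^p(\sY_T,q).
$$
\end{prop}
\begin{proof}
Let $\bar D\subset\bar X$ be the geometric generic fibre of $\sD$. The $\bar D$
are cofinal among the proper closed subsets of $\bar X$, so by \ref{support} (i)
\begin{equation}\label{limit}
CH^p(\bar X,q)=\varinjlim_\sD CH^p_{\bar D}(\bar X,q).
\end{equation}
An element $\eta\in CH^p_{\bar D}(\bar X,q)$ comes from a class on
$\sY\times_{\A^1}T'$ with supports over $\sD$. Here $T'$ is a connected curve,
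\'etale over $T$, with $\C(T')\subset\bar K$. This inclusion determines a lifting
to $T'$ of a small interval $(0,\eps_0)$. Restricting the cycle class to the
fibre over the lifting of $\eps$, we obtain
$$
\cl_\sD(\eta)\in H^{n+1}(X,X-\sD).
$$
This class is invariant under transport in $\eps$, since it is the restriction of
a class on the total space. Two choices of $T'$, and of the class over it, agree
over a third curve. So $\cl_\sD$ is a well-defined homomorphism, compatible with
enlarging $\sD$. By \ref{support} (ii), applied to $X_\eps$, the image of
$\cl_\sD(\eta)$ in $H^{n+1}(X)$ is torsion.

Represent the $\gamma_i$ by polygons, fixed once and for all. Since
$\sum m_i\tr(\gamma_i,c)$ comes from $H_{n+1}(\sY_T)$, its boundary
$\sum m_i(\gamma_ic-c)$ is zero in $H_n(X)$. Hence for each $\sD$ there exists
$$
\beta_\sD\in H_{n+1}(X,X-\sD)\mbox{ \ \ \ with \ \ \ }
\partial\beta_\sD=\sum_im_i(c_\sD-\gamma_ic_\sD).
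$$
We define
$$
\lambda(\eta)=\langle\cl_\sD(\eta),\beta_\sD\rangle\in\Z.
$$
Two choices of $\beta_\sD$ differ by the image of an element of $H_{n+1}(X)$,
which pairs to zero with a torsion class. So $\lambda(\eta)$ does not depend on
this choice. For $\sD\subset\sD'$ the image of $\beta_{\sD'}$ is a possible
choice for $\beta_\sD$, by \ref{torus}. Therefore $\lambda$ is a homomorphism on
the limit (\ref{limit}).

Now let $\xi\in CH^p(\sY_T,q)$. By \ref{support} (i) it lifts to a class with
supports in $\sD\cap\sY_T$, for some $\sD$. Its cycle class is an element
$$
\theta\in H^{n+1}(\sY_T,\sY_T-\sD)
$$
which maps to $\cl(\xi)$ and which restricts to $\cl_\sD(\bar\xi)$ on the fibre.
Transporting a cycle which represents $c_\sD$ along $\gamma_i+\eps$, we obtain an
$(n+1)$-chain $C_i$ in $\sY_T-\sD$. Its boundary lies in $X-\sD$ and represents
$\gamma_ic_\sD-c_\sD$. We may represent $\beta_\sD$ by a chain $C$ in $X$ with
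$\partial C=-\sum m_i\partial C_i$. Then $\zeta'=C+\sum m_iC_i$ is a cycle. Since
the $C_i$ avoid $\sD$,
$$
\langle\cl(\xi),\zeta'\rangle=\langle\theta,C\rangle=\lambda(\bar\xi).
$$
Finally, $\zeta$ and $\zeta'$ have the same image in $H_{n+1}(\sY_T,X)$. Their
difference comes from $H_{n+1}(X)$, and it pairs to zero with $\cl(\xi)$ by
\ref{support} (ii).
\end{proof}

\section{Higher Chow cycles on a family of quadrics}

From now on we fix $q\geq1$ and $r\geq1$, and we set
$$
p=q+2\mbox{ \ \ \ and \ \ \ }n=q+3,\mbox{ \ \ \ so that \ }2p-q=n+1.
$$
On $\A^q$, with coordinates $a_1,\ldots,a_q$, consider the polynomial
$$
s=\prod_{i=0}^r(a_1-i)\cdot\prod_{j=2}^qa_j(a_j-1).
$$
Let $(x_0:\cdots:x_4:y)$ be coordinates on $\P^5$, and let
$Y^\circ\subset\P^5\times\A^q$ be given by
$$
x_0^2+x_1x_2+x_3x_4=s^2y^2.
$$
This is an irreducible variety of dimension $n+1$. It is non-singular outside of
the locus $Z=\{x_0=\cdots=x_4=s=0\}$ of the vertices of the singular fibres.
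Dividing the $x_j$ by $sy$, one identifies the open subset $A=\{sy\neq0\}$ with
$Q\times W$, where
$$
Q=\{x_0^2+x_1x_2+x_3x_4=1\}\subset\A^5\mbox{ \ \ \ and \ \ \ }
W=\{s\neq0\}\subset\A^q.
$$

We want projective hypersurfaces which avoid $Z$, so we contract $Z$ to a point.
Let $N=q+6$, and consider the morphism
$$
\pi^\circ=(x_0:\cdots:x_4:y:sy:sya_1:\cdots:sya_q):Y^\circ\longrightarrow\P^N.
$$
Let $o\in\P^N$ be the point where all coordinates but the sixth vanish. Then
$(\pi^\circ)^{-1}(o)=Z$. Let $g_0$ be the product of the sixth and the seventh
coordinate of $\P^N$. It vanishes at $o$, and it pulls back to $sy^2$.

\begin{lemma}\label{model}
There exists a smooth irreducible projective variety $Y$ which contains
$Y^\circ-Z$ as an open subset, and to which $\pi^\circ$ and the projection to
$\A^q$ extend as morphisms $\pi:Y\to\P^N$ and $a:Y\to\P^q$, with the following
properties.
\begin{enumerate}
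\item For $U=Y-\pi^{-1}(o)$ one has $U\cap a^{-1}(\A^q)=Y^\circ-Z$.
\item $A=\pi^{-1}(\{g_0\neq0\})$, and $\pi:A\to\{g_0\neq0\}$ is a closed
embedding.
\end{enumerate}
\end{lemma}
\begin{proof}
Take the closure of the graph of $\pi^\circ$ in $\P^5\times\P^q\times\P^N$. Its
part over $\A^q$ is $Y^\circ$, since $Y^\circ$ is proper over $\A^q$. Let $Y$ be
a projective desingularization which is an isomorphism over $Y^\circ-Z$. Then (i)
holds, because $(\pi^\circ)^{-1}(o)=Z$.

The ring $\sO(A)$ is generated by the $x_j/y$, the $a_j$, $s$ and $s^{-1}$. All
of them are pull-backs of regular functions on $\{g_0\neq0\}$, so
$A\to\{g_0\neq0\}$ is a closed embedding. In particular it is proper. Therefore
the dense open subset $A$ of $\pi^{-1}(\{g_0\neq0\})$ is also closed in it.
\end{proof}

\begin{prop}\label{cycles}
There exist $\xi_1,\ldots,\xi_r\in CH^p(U,q)$ whose cycle classes restrict to
linearly independent elements of $H^{n+1}(A,\Q)$.
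\end{prop}
\begin{proof}
Consider the two families of planes
$$
\Pi^\pm=\{x_1=x_3=0,\ x_0=\pm sy\}\subset Y^\circ-Z.
$$
They are closed of codimension $2$ in $Y^\circ-Z$, they are smooth over $\A^q$,
and they coincide over $\{s=0\}$. For $i=1,\ldots,r$ let $\Gamma_i^\pm$ be the
graph of
$$
(a_1/i,a_2,\ldots,a_q):\Pi^\pm\longrightarrow\square^q.
$$
By \ref{model} (i), the graph of $a:Y^\circ-Z\to\A^q$ is closed in
$U\times\A^q$. Hence $\Gamma_i^\pm$ is a closed subvariety of $U\times\square^q$,
of codimension $q+2=p$. Being smooth over $\square^q$, it meets all faces
transversally. The facets correspond to hyperplanes in $\{s=0\}$, so
$\Gamma_i^+-\Gamma_i^-$ restricts to zero on each of them. Let
$\xi_i\in CH^p(U,q)$ be its class.

On $A=Q\times W$ one has $\Pi^\pm=L^\pm\times W$, where
$L^\pm=\{x_1=x_3=0,\ x_0=\pm1\}$. By \ref{notations}, $\cl(\xi_i)|_A$ is, up to a
non-zero constant, the exterior product of $[L^+]-[L^-]\in H^4(Q)$ with the class
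of
$$
d\log\frac{a_1}{a_1-i}\wedge d\log\frac{a_2}{a_2-1}\wedge\cdots\wedge
d\log\frac{a_q}{a_q-1}
$$
in $H^q(W,\C)$. These $r$ classes are linearly independent, as $W$ is a product
of punctured lines. The cycle $L^++L^-$ is the zero locus of the two functions
$x_1,x_3$ on $Q$, so $[L^+]-[L^-]=2[L^+]$. The $4$-sphere
$$
\{x_0\in{\mathbb R},\ x_2=\bar x_1,\ x_4=\bar x_3\}\subset Q
$$
meets $L^+$ transversally in one point, hence $[L^+]$ is not torsion. The
proposition follows from the K\"unneth formula.
\end{proof}

\section{The monodromy of the hypersurface sections}

Choose an even integer $d\geq n+5$ such that $\pi_*\omega_Y\otimes\sO(d)$ is
generated by global sections. For a form $f$ of degree $d$ on $\P^N$, let
$X_f\subset Y$ be the zero scheme of $\pi^*f$. By Bertini's theorem we can fix
$f_0$ with $f_0(o)\neq0$ and with $X_{f_0}$ smooth and connected. Consider the
vector space and the affine space
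$$
V=g_0^2\cdot H^0(\P^N,\sO(d-4))\mbox{ \ \ \ and \ \ \ }B=f_0+V.
$$
For $f\in B$ one has $f(o)=f_0(o)\neq0$, so the projective scheme $X_f$ is
contained in $U$. Let $\sX\subset U\times B$ be the universal hypersurface. Let
$\Delta\subset B$ be the closed subset of those $f$ for which $X_f$ is singular,
and let $S=B-\Delta$. Over $S$ the fibres are smooth, projective and connected,
of dimension $n$.

On $A$ we regard $f$ as the function $f/g_0^{d/2}$. Since $d-4\geq n+1$,
\ref{model} (ii) implies that one can prescribe the jet of order $n+1$ of
$f\in B$ at a point of $A$, or its jets of order $1$ at two points of $A$.

\begin{lemma}\label{discriminant} \ \
\begin{enumerate}
\item For all $f\in B$, the hypersurface $X_f$ is smooth at the points outside
of $A$. The total space $\sX$ is smooth.
\item $\Delta$ is an irreducible hypersurface. For $f$ in a dense open subset of
$\Delta$, the only singularity of $X_f$ is one ordinary double point.
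\end{enumerate}
\end{lemma}
\begin{proof}
At a point of $Y-A$ the elements of $V$ vanish to second order, so $f$ and $f_0$
have the same jet of order $1$. On $A$ the system $V$ has no base points. This
gives (i).

For $z\in A$, the $f$ which are singular at $z$ form an affine subspace of
codimension $n+2$ in $B$. So the variety of such pairs $(z,f)$ is irreducible, of
dimension $\dim B-1$, and by (i) its image is $\Delta$. The pairs with a
degenerate Hessian form a proper closed subset. The $f$ with two singular points
form a set of codimension at least $2(n+2)-2(n+1)=2$ in $B$. This gives (ii).
\end{proof}

Let $X$ be the fibre over a base point of $S$, and let $G=\pi_1(S)$. We regard
the traces $\tr(\gamma,x)$, for $\gamma\in G$, as elements of $H_{n+1}(\sX,X)$.
The next statement is compatible with transport along paths in $S$, so it does not
depend on the base point.

\begin{prop}\label{tubes}
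Let $c\in H_n(X)$ be a class which is not fixed by $G$, and let
$\kappa\in H_{n+1}(A)$. Then there exist an integer $m\geq1$ and a class
$\zeta_0\in H_{n+1}(\sX)$ such that
\begin{enumerate}
\item $\zeta_0$ and $m\kappa$ have the same image in $H_{n+1}(U)$
\item the image of $\zeta_0$ in $H_{n+1}(\sX,X)$ is an integral linear
combination of the traces $\tr(\gamma,c)$, for $\gamma\in G$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Lambda=\{f+tg_0^{d/2};\ t\in\C\}\subset B$, for a general $f\in B$. We may
assume that the base point lies on $\Lambda$. A general line with a given
direction avoids a given subset of codimension $2$, and by generic smoothness it
is transversal to $\Delta$. Let $\sX_\Lambda\to\Lambda$ be the restriction of the
family. Its part over $A$ is the graph of the function $-f/g_0^{d/2}$. So we have
an open embedding $A\to\sX_\Lambda$, whose composite with $\sX_\Lambda\to U$ is
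the inclusion. By \ref{discriminant}, $\sX_\Lambda$ is smooth, and the proper map
$\sX_\Lambda\to\Lambda$ has non-degenerate critical points, with distinct
critical values.

Join the critical values to the base point by disjoint paths. Let $E_j$ be the
union of the $j$-th path with a small disc around its end, and let $\mu_j\in G$
be the corresponding simple loop. By Lefschetz theory (\cite{La}, \S5), the group
$H_{n+1}(\sX_{E_j},X)$ is infinite cyclic, generated by a thimble $\Theta_j$, and
the $\Theta_j$ generate $H_{n+1}(\sX_\Lambda,X)$.

Since $B$ is simply connected and $\Delta$ is irreducible, the meridians around
$\Delta$ generate $G$, and they are all conjugate. One of them moves $c$. Hence
for each $j$ there is some $\gamma_j\in G$ such that $\mu_j$ moves $\gamma_jc$.
The trace $\tr(\mu_j,\gamma_jc)$ is defined in $H_{n+1}(\sX_{E_j},X)$, and its
boundary is non-zero. So it equals $k_j\Theta_j$, for some integer $k_j\neq0$. By
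(\ref{cocycle}),
$$
k_j\Theta_j=\tr(\mu_j\gamma_j,c)-\tr(\gamma_j,c)\mbox{ \ \ \ in \ }
H_{n+1}(\sX,X).
$$
Let $m$ be a common multiple of the $k_j$, and let $\zeta_0$ be the image of
$m\kappa$ under $A\to\sX_\Lambda\to\sX$.
\end{proof}

It remains to find a curve in $B$ which satisfies assumption \ref{toric} and
which sees all of $G$. Choose a point $P\in A$ and holomorphic coordinates
$z_0,\ldots,z_n$ at $P$. Choose $f_1\in B$ whose jet of order $n+1$ at $P$ is
$z_0\cdots z_n$, and choose any $f_2\in S$. For $g\in V$ consider the curve
$$
f_g:\A^1\longrightarrow B,\mbox{ \ \ \ }f_g(t)=(1-t)f_1+tf_2+t(1-t)g.
$$
Let $\phi:\sY\to\A^1$ be the pull-back of $\sX$, and let $T=f_g^{-1}(S)$. Note
that $1\in T$ and $0\notin T$. The variety $\sY$ is integral, being a Cartier
divisor in $Y\times\A^1$ with integral generic fibre and without vertical
components.

\begin{lemma}\label{curve}
For general $g\in V$ the following holds.
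\begin{enumerate}
\item $\pi_1(T)\to G$ is surjective.
\item $\phi$ satisfies assumption \ref{toric} at the point $(P,0)$.
\item The class $c\in H_n(X)$ of lemma \ref{torus} is not fixed by $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We use a contracted section, as in Koll\'ar \cite{Ko}. Let
$M\subset\A^1\times V$ be the open set of all $(t,g)$ with $f_g(t)\in S$. The map
$M\to S$ has a section, given by $t=1/2$, so it is surjective on fundamental
groups. Let $V'\subset V$ be a dense Zariski open subset over which $M\to V$ is a
topological fibre bundle, and let $M'$ be its preimage. Then
$\pi_1(M')\to\pi_1(M)$ is surjective, since $M$ is smooth and connected. The
bundle $M'\to V'$ has connected fibres, and it has the section $t=1$. So
$\pi_1(M')$ is generated by the fundamental groups of a fibre and of this
section. The section is mapped to the point $f_2$, and (i) follows for $g\in V'$.

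(ii) Near $(P,0)$ the equation of $\sY$ is $F(z,t)=0$, where
$F=f_g(t)/g_0^{d/2}$. For general $g$ the number $b=(\partial F/\partial t)(P,0)$
is not zero. Then $\sY$ is locally the graph of a function $t=\phi(z)$, and
$$
\phi=-b^{-1}z_0\cdots z_n+(\mbox{terms of order}\geq n+2).
$$
Rescaling $z_0$ gives (ii).

(iii) By the choice of $d$ and by \ref{model} (ii), there is a section $\Omega$
of $\omega_Y\otimes\pi^*\sO(d)$ which does not vanish at $P$. The residue of
$\Omega/f_g(\eps)$ is a holomorphic $n$-form on $X_\eps$. Near $(P,0)$ the
function $F(z,t)$ is a unit times $\phi(z)-t$, so this residue has the shape
required in \ref{torus} (ii). Hence $c\neq0$ in $H_n(X,\Q)$.

Assume that $c$ is fixed by $G$. The representation of $G$ on $H_n(X,\Q)$ is
semi-simple (\cite{De}, 4.2.6), so there is an invariant class
$u\in H^n(X,\Q)$ with $\langle u,c\rangle\neq0$. By the global invariant cycle
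theorem (\cite{De}, 4.1.1), $u$ extends to every smooth compactification of the
family over $S$. In particular it extends to the smooth variety $\sX$. But by
\ref{torus} (i) the class $c$ is zero in $H_n(\sY)$, hence in $H_n(\sX)$. This is
a contradiction.
\end{proof}

\section{Free summands of Chow groups and of $K$-groups}

We keep the notations of sections 3 and 4, with $g$ chosen as in \ref{curve}.
Let $\bar X$ be the geometric generic fibre of $\phi$, as in section 2. It is a
smooth connected projective variety of dimension $q+3$ over $\bar K$. For
$\xi\in CH^{q+2}(U,q)$ we write $\bar\xi$ for the pull-back under $\bar X\to U$.

\begin{thm}\label{main}
For each $\kappa\in H_{q+4}(A)$ there exist an integer $m\geq1$ and a
homomorphism $\lambda:CH^{q+2}(\bar X,q)\to\Z$ such that
$$
\lambda(\bar\xi)=m\cdot\langle\cl(\xi)|_A,\kappa\rangle
\mbox{ \ \ \ for all \ }\xi\in CH^{q+2}(U,q).
$$
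\end{thm}
\begin{proof}
By \ref{curve} (iii) we can apply \ref{tubes} to the class $c$ of the vanishing
torus. We obtain $m$ and $\zeta_0\in H_{n+1}(\sX)$, with image
$\sum m_i\tr(\gamma_i,c)$ in $H_{n+1}(\sX,X)$. By \ref{curve} (i) the $\gamma_i$
lift to $\pi_1(T,\eps)$, so the same sum defines an element of
$H_{n+1}(\sY_T,X)$. Its boundary in $H_n(X)$ is zero, because it can be computed
in $\sX$. Hence this element is the image of some $\zeta\in H_{n+1}(\sY_T)$. Let
$\lambda$ be the homomorphism attached to $\zeta$ in \ref{linking}.

The image of $\zeta$ in $H_{n+1}(\sX)$ differs from $\zeta_0$ by a class coming
from $H_{n+1}(X)$, and by \ref{support} (ii) such a class pairs to zero with
$\cl(\xi)$. Omitting the pull-backs from the notation, we find
$$
\lambda(\bar\xi)=\langle\cl(\xi),\zeta\rangle=\langle\cl(\xi),\zeta_0\rangle
=m\cdot\langle\cl(\xi)|_A,\kappa\rangle,
$$
where the last equality is \ref{tubes} (i).
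\end{proof}

\begin{proof}[Proof of theorem 1, \textup{(i)}]
Let $\xi_1,\ldots,\xi_r$ be the classes of \ref{cycles}. Choose
$\kappa_1,\ldots,\kappa_r\in H_{q+4}(A)$ such that the matrix
$(\langle\cl(\xi_i)|_A,\kappa_j\rangle)$ has non-zero determinant. By \ref{main}
we obtain a homomorphism
$$
(\lambda_1,\ldots,\lambda_r):CH^{q+2}(\bar X,q)\longrightarrow\Z^r
$$
whose image has finite index. This image is free of rank $r$, so it splits off.

The field $\bar K$ is algebraically closed, of characteristic zero, and it has the
cardinality of the continuum. Hence it is isomorphic to $\C$. Such an isomorphism
turns the scheme $\bar X$ into a smooth connected projective complex variety
$X'$, with the same higher Chow groups. This settles the case $p=q+2$, $n=q+3$.

For arbitrary $p$ and $n$ with $q+2\leq p\leq n-1$, take
$X=X'\times\P^{n-q-3}$. By the projective bundle formula \cite{B1},
$$
CH^p(X,q)=\bigoplus_{j=0}^{n-q-3}CH^{p-j}(X',q),
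$$
and $j=p-q-2$ occurs in this sum.
\end{proof}

\begin{proof}[Proof of theorem 2]
Let $X$ be as in theorem 1, (i), for $p=q+2$. For $q\geq1$ the Chern class
$c_p:K_q(X)\to CH^p(X,q)$ is a homomorphism, and it becomes surjective after
tensoring with $\Q$ (\cite{B1}, \cite{Le}). Its composite with a surjection
$CH^p(X,q)\to\Z^r$ has an image which is free of rank $r$, and this image splits
off $K_q(X)$.
\end{proof}

\begin{rmk}
The variety $Y$, the cycles $\xi_i$, the point $P$ and the forms
$f_0,f_1,f_2,g$ can all be chosen over $\bar\Q$. Then $\bar X$ and the
$\bar\xi_i$ are defined over the algebraic closure of $\Q(t)$. Composing the
$\lambda_j$ with the base change to $\bar K$, one sees that theorem 1, (i), and
theorem 2 already hold over this field. Our construction of $\lambda$ uses the
parameter $t$, and it does not give an example over $\bar\Q$.
\end{rmk}

\end{document}
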